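\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\Qbar}{\overline{\Q}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

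\begin{document}

\title[Abelian surfaces of each rank up to 8]{Infinitely many absolutely simple abelian surfaces of each rank up to 8 over every number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every number field $K$ and every integer $1\le r\le 8$, we show that infinitely many genus $2$ curves over $K$ have an absolutely simple Jacobian of rank exactly $r$. The curves lie in a pencil on a rational surface. Their ranks are bounded by descent along a chain of four $2$-isogenies, with the bad primes supplied by Kai's theorem on linear patterns of prime elements.
\end{abstract}

\maketitle

\section{Introduction}

By the Mordell--Weil theorem, an abelian variety $A$ over a number field $K$ has a finite rank $\rk A(K)$. If we fix $K$ and the dimension, it is not known which integers occur as the rank infinitely often. Specializing a family with $r$ independent sections gives infinitely many abelian varieties of rank \emph{at least} $r$. The difficulty is to show that infinitely many of them acquire no further points.

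For elliptic curves, there has been rapid progress since Koymans and Pagano \cite{KP24} combined $2$-descent with Kai's number field version \cite{Kai} of the Green--Tao--Ziegler theorem. Rank $1$ over every number field was obtained by Koymans--Pagano \cite{KP25} and by Zywina \cite{Zyw25a}, and rank $2$ over $\Q$ by Zywina \cite{Zyw25b}. Zywina then obtained every rank $r\le 4$ over every number field \cite{Zyw26}.

In higher dimension, the problem has a different character according to whether $A$ is allowed to decompose. If $A$ is isogenous to a product, its rank can be computed one factor at a time; Gajovi\'c and Park \cite{GP} use this to construct hyperelliptic Jacobians of various small ranks. For absolutely simple varieties, Koymans and Morgan \cite{KM} obtained rank $1$ in every dimension over every number field. We know of no result that gives, over an arbitrary number field, infinitely many absolutely simple abelian surfaces of a prescribed rank $r\ge 3$. We prove the following.

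\begin{thm}\label{thm-main}
Let $K$ be a number field and let $1\le r\le 8$. There are infinitely many genus $2$ curves over $K$ whose Jacobians $J$ satisfy
\[
\rk J(K)=r,\qquad \End(J_{\overline K})=\Z,\qquad \Sh(J/K)[2]=0,
\]
and no two of these Jacobians are isogenous over $\overline K$.
\end{thm}

For each $r$, the curves are members of a single pencil, which does not depend on $K$. When $3\le r\le 8$, this pencil has the form
\begin{equation}\label{eq-pencil}
y^2=(1-21x)(1-11x)\,Q(t,x^2),
\end{equation}
where $Q(t,X)\in\Q[t,X]$ has degree $2$ in each variable. We say that a subset of $\PP^1(K)$ is \emph{dense at the finite places} if it is dense in $\prod_{v\in S}\PP^1(K_v)$ for every finite set $S$ of finite places of $K$.

\begin{thm}\label{thm-pencil}
For each $1\le r\le 8$, there is a polynomial $f\in\Q[t,x]$, of degree $2$ in $t$ and degree $6$ in $x$, with the following property. Let $J_t$ be the Jacobian of $y^2=f(t,x)$. Then for every number field $K$, the set of $t\in\PP^1(K)$ with $\rk J_t(K)=r$ and $\Sh(J_t/K)[2]=0$ is dense at the finite places.
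\end{thm}

Since $f$ is quadratic in $t$, the total space of the pencil is a rational surface, and its geometric Mordell--Weil rank can be read off from the singular fibres. We choose $f$ so that this rank is attained over $\Q(t)$, all singular fibres lie over rational points, and the Galois group of $f$ over $\Q(t)$ is a $2$-group. An auxiliary elliptic curve of positive rank lets us meet these requirements simultaneously. Multiplication by $2$ on $J_t$ then factors into four isogenies of degree $2$, and we use Kai's theorem to find values of $t$ for which all four Selmer groups are as small as the sections allow.

The descent works in any dimension (Theorem \ref{thm-general}). Its model is Zywina's treatment of elliptic surfaces with a $2$-isogeny and rational singular fibres \cite{Zyw26}. The use of auxiliary primes to shrink a Selmer group goes back to Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer \cite{CSS} and to Mazur and Rubin \cite{MR10}, and it was first combined with Kai's theorem in \cite{KP24}.

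\section{Singular fibres and sections}

\subsection{The generic rank}
Let $f\in\Q[t,x]$ have degree $2$ in $t$ and degree $6$ in $x$. We view $f$ as a form on $\PP^1\times\PP^1$, so each $s\in\PP^1(\Qbar)$ gives a binary sextic $f(s,x)$. We call $f$ \emph{nodal} if the generic sextic is separable and every $f(s,x)$ is nonzero with no root of multiplicity greater than $2$.

Suppose that $f$ is nodal. The Jacobian $J/\Q(t)$ of $C\colon y^2=f(t,x)$ is then semistable everywhere. Let $\Sigma$ be the set of $s$ for which $f(s,x)$ has a double root. The toric rank $\tau_s$ of $J$ at $s$ is the number of double roots, provided that there are at most two. Each double root gives a node with local equation $UV=\pi^m$, where $\pi$ is a uniformizer at $s$; we call $m$ the \emph{thickness} of the node.

\begin{lem}\label{lem-generic-rank}
Let $f$ be nodal. Suppose that whenever $x_0\in\PP^1(\Qbar)$ and $f(t,x_0)$ is a nonzero square in $\Qbar(t)$, the point $x_0$ is rational and $f(t,x_0)$ is a square in $\Q(t)$. Then
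\[
\rk J(\Q(t))=\rk J(\Qbar(t))=\sum_{s\in\Sigma}\tau_s-8 .
\]
\end{lem}

\begin{proof}
Let $\mathcal C\to\PP^1_{\Qbar}$ be the minimal regular model of $C$. The equation $y^2=f(t,x)$ defines a conic over $\Qbar(x)$, so $\mathcal C$ is a rational surface. Its Euler characteristic is therefore $2+\rho$, where $\rho$ is the Picard number. A fibre with $n_s$ components has $n_s-1+\tau_s$ nodes, so
\[
2+\rho=-4+\sum_{s}(n_s-1+\tau_s).
\]
The Shioda--Tate formula \cite{Shi} states that $\rk J(\Qbar(t))=\rho-2-\sum_s(n_s-1)$. This gives the second equality.

For the first, let $\iota$ be the hyperelliptic involution and let $D$ be a divisor of degree $0$ on $C$ over $\Qbar(t)$. The closure of $D-\iota D$ in $\mathcal C$ has degree $0$ on the conic over $\Qbar(x)$, so it is principal there. Hence $D-\iota D$ is linearly equivalent on $C$ to a combination of closed points $Z$ with constant $x$-coordinate. Applying $1-\iota$ again shows that $4D$ is equivalent to a combination of the divisors $Z-\iota Z$. If $Z\ne\iota Z$, then $f(t,x(Z))$ is a nonzero square in $\Qbar(t)$, and so $Z$ is defined over $\Q(t)$ by hypothesis.
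\end{proof}

\subsection{Constructing the pencils}
Put $F(x)=(1-21x)(1-11x)$. Let $\XX$ be the set of $x\in\Q$ for which the four numbers $1\pm21x$, $1\pm11x$ are nonzero and lie in a single class of $\Q^\times/\Q^{\times2}$. Note that $0\in\XX$ and $\XX=-\XX$. For $x\in\XX$, the numbers
\begin{equation}\label{eq-squares}
F(x),\qquad F(-x),\qquad 21^{-2}-x^2,\qquad 11^{-2}-x^2
\end{equation}
are nonzero squares.

\begin{lem}\label{lem-X}
The set $\XX$ contains arbitrarily small positive numbers.
\end{lem}

\begin{proof}
The relation
\[
(w_1^2:w_2^2:w_3^2:w_4^2)=(1-21x:1+21x:1-11x:1+11x)
\]
defines a smooth curve in $\PP^3$. It is a $(\Z/2\Z)^3$-cover of the $x$-line branched at four points, so it has genus $1$. It contains the $24$ rational points
\[
(1:\pm1:\pm1:\pm1),\qquad(1:\pm8:\pm4:\pm7),\qquad(8:\pm1:\pm7:\pm4),
\]
which lie over $x=0$, $3/65$ and $-3/65$. By Mazur's theorem \cite{Maz}, it has infinitely many rational points. With $(1:1:1:1)$ as origin, these form an infinite subgroup of the compact group of real points, so they accumulate at the origin.
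\end{proof}

Number the roots of a nodal $f$ in $\overline{\Q(t)}$ from $1$ to $6$. Recall that $J[2]$ is the group of even subsets of $\{1,\dots,6\}$ modulo complementation, and that the Weil pairing is the parity of the intersection. We write $[ij]$ for the class of $\{i,j\}$. If the roots $i$ and $j$ come together at $s$, then the vanishing cycle of the resulting node is $[ij]$ modulo $2$.

Let $G\subset S_6$ be the group of order $16$ that preserves $\{1,2\}$ and $\{\{3,4\},\{5,6\}\}$. We say that $s$ has \emph{type} $[ij]^m$ if its fibre has exactly one node, this node has thickness $m$, and it is formed by the roots $i$ and $j$, up to the action of $G$. The type $[35]^1[46]^1$, with exactly two nodes, is defined in the same way.

\begin{thm}\label{thm-construction}
For each $1\le r\le8$, there is a nodal $f$, together with a numbering of its roots, such that the following hold.
\begin{enumerate}
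\item We have $\Sigma\subset\PP^1(\Q)$ and $\rk J(\Q(t))=\sum_s\tau_s-8=r$.
\item The Galois group of $f$ over $\Q(t)$ is contained in $G$.
\item There are $s_1,\dots,s_4\in\Sigma$ such that $s_1$ has type $[13]^2$ and $s_3$ has type $[34]^1$. If $r\ge3$, then $s_2=s_4$ has type $[35]^1[46]^1$. If $r\le2$, then $s_2$ has type $[35]^2$ and $s_4$ has type $[12]^1$.
\item Join two roots if some Galois conjugate of the pair over $\Qbar(t)$ forms the only node of a fibre. The resulting graph on the six roots is connected.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose first that $3\le r\le8$, and put $n=\lceil r/2\rceil\in\{2,3,4\}$. Using Lemma \ref{lem-X}, choose small $x_1,\dots,x_4\in\XX$ such that
\begin{itemize}
\item $x_1=\dots=x_{5-n}$, and there are no other equalities among the $x_j$;
\item $x_1,x_2,x_3>0$;
\item $x_4>0$ if $r$ is even, and $x_4=0$ if $r$ is odd.
\end{itemize}
Let $E$ be the complete curve of arithmetic genus $1$ given by
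\[
Y^2=\Delta(X):=\prod_{j=1}^4(X-x_j^2).
\]
It is smooth if $n=4$, has a node if $n=3$, and has a cusp if $n=2$. Let $\Omega$ be the set of points of $E$ with $X\in\{0,\infty,21^{-2},11^{-2}\}$. By \eqref{eq-squares}, these are rational points of the smooth locus $E^0$. We have $\#\Omega=8$ if $r$ is even and $\#\Omega=7$ if $r$ is odd. Taking a point of $\Omega$ as origin makes $E^0$ an algebraic group. Its $2$-torsion is rational, of order $4$, $2$ or $1$ according as $n=4$, $3$ or $2$.

We claim that $E^0(\Q)$ is infinite. This is clear if $n<4$, since $E$ is then a rational curve. Let $n=4$ and $\delta=\max_j x_j^2$. With respect to the invariant differential $dX/Y$, the component of $E(\R)$ containing the points with $X\ge\delta$ has length at least $\int_\delta^\infty X^{-2}\,dX=1/\delta$. The two points of $\Omega$ with $Y>0$ and $X=21^{-2},11^{-2}$ lie on this component, at a positive distance that stays bounded as $\delta\to0$. For small $\delta$, their difference therefore does not have order at most $12$, so it has infinite order by Mazur's theorem.

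We may thus choose $P_0=(X_0,Y_0)\in E^0(\Q)$ with $Y_0\neq0$ and
\begin{equation}\label{eq-generic}
2P_0\ne P+P'\qquad\text{for all }P,P'\in\Omega .
\end{equation}
Let $M\in\Q[X]$ be the polynomial of degree at most $1$ with $M(X_0)=Y_0$ and $M^2\equiv\Delta$ modulo $(X-X_0)^2$. Define
\[
Q(t,X)=(X-X_0)^2t^2-2M(X)t+\frac{M(X)^2-\Delta(X)}{(X-X_0)^2},\qquad f=F(x)\,Q(t,x^2).
\]
The discriminant of $Q$ with respect to $t$ is $4\Delta(X)$. The curve $Q=0$ in $\PP^1\times\PP^1$ is identified with $E$ by means of the function $t=(Y+M)/(X-X_0)^2$, whose polar divisor is $2(P_0)$. Hence the roots of $Q(s,X)$ are the $X$-coordinates of the fibre of $t\colon E\to\PP^1$ over $s$. Such a fibre is either a pair $P,P'\in E^0$ with $P+P'=2P_0$, or the singular point of $E$ counted twice.

The sextic $f(s,x)$ has a multiple root exactly when this fibre is a double point or meets $\Omega$. By \eqref{eq-generic}, the two cases exclude each other, and no fibre contains two points of $\Omega$. We consider them in turn.

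\emph{The fibre is a double point.} This point lies in $P_0+E^0[2]$ or is the singular point of $E$. There are $n$ such fibres, all over rational values of $s$. For each of them, $f(s,x)$ has two double roots and two simple roots. At $s=\infty$, we have $Q/t^2=(X-X_0)^2-2M/t+O(1/t^2)$ with $M(X_0)\ne0$, so both nodes have thickness $1$.

\emph{The fibre meets $\Omega$.} There are $\#\Omega$ such fibres, all over rational values of $s$. For each of them, $f(s,x)$ has one double root and four simple roots. At a point of $\Omega$ with $X\neq0$, both $t$ and $X$ are unramified. If $X=21^{-2}$ or $11^{-2}$, then a root of $Q(t,x^2)$ crosses a root of $F$ transversally, and the node has thickness $2$. If $X=\infty$, then $1/x^2$ vanishes to first order in $t-s$ at two opposite roots, and the node has thickness $1$.

It follows that $f$ is nodal, that $\Sigma\subset\PP^1(\Q)$, and that $\sum_s\tau_s=2n+\#\Omega=r+8$. If $f(t,x_0)$ is a nonzero square in $\Qbar(t)$, then $\Delta(x_0^2)=0$, so $x_0=\pm x_j$ for some $j$. In this case,
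\[
f(t,\pm x_j)=F(\pm x_j)\left((x_j^2-X_0)\,t-\frac{M(x_j^2)}{x_j^2-X_0}\right)^2
\]
is a square in $\Q(t)$ by \eqref{eq-squares}. Lemma \ref{lem-generic-rank} now gives (1).

Let $1,2$ be the roots of $F$, and let $\{3,4\}$ and $\{5,6\}$ be the pairs of opposite roots of $Q(t,x^2)$. Then (2) holds. For (3), take $s_2=s_4=\infty$, and let $s_1$ and $s_3$ be the values of $t$ at points of $\Omega$ with $X=21^{-2}$ and $X=\infty$. Since $X$ has simple poles on $E$, it is not a square in $\Qbar(E)$, and so $Q(t,x^2)$ is irreducible over $\Qbar(t)$. Each of $1,2$ is therefore joined to each of $3,4,5,6$, which proves (4).

For $r=1$ and $r=2$, we take respectively
\begin{align*}
f&=\big((x-1)(x-t)+1\big)\,(x^2-tx+1)\,(x-3)(x-4),\\
f&=(x^2-tx+9)\,(x^2-tx+1)\,(x-2)(x-8).
\end{align*}
Let $\{1,2\}$ and $\{3,4\}$ be the roots of the first and second factors, and let $5,6$ be the constant roots. The singular fibres with $s\neq\infty$ are as follows.
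\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|cccc}
\text{type}&[12]^1&[34]^1&[15]^2,\ [16]^2&[35]^2,\ [36]^2\\ \hline
r=1&-1,\ 3&\pm2&7/2,\ 13/3&10/3,\ 17/4\\
r=2&\pm6&\pm2&13/2,\ 73/8&5/2,\ 65/8
\end{array}
\]
At $s=\infty$, the multiple roots are a double root at $x=\infty$ and, if $r=2$, a double root at $x=0$. Thus $\sum_s\tau_s=r+8$. The only $x_0$ for which $f(t,x_0)$ is a nonzero square in $\Qbar(t)$ are $x_0=\infty$, with value $1$, and, if $r=2$, the point $x_0=0$, with value $144$. Now (1) follows from Lemma \ref{lem-generic-rank} and (2) is clear. Parts (3) and (4) follow from the table, as $[15]$ and $[13]$ lie in the same $G$-orbit.
\end{proof}

\begin{lem}\label{lem-thin}
Let $f$ be as in Theorem \ref{thm-construction} and let $K$ be a number field. For all $t\in\PP^1(K)$ outside a thin set, we have $\rk J_t(K)\ge r$ and $\End(J_{t,\overline K})=\Z$.
\end{lem}

\begin{proof}
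Outside a thin set, the specialization map $J(K(t))\to J_t(K)$ is injective \cite[\S11.1]{SerMW}, and $J_t/K$ has the same $2$-adic Galois image as $J/K(t)$ \cite[\S10.6]{SerMW}. The first assertion follows.

By the Picard--Lefschetz formula, each edge $\{i,j\}$ of the graph in Theorem \ref{thm-construction}(4) gives an element $z\mapsto z+m\langle z,\gamma\rangle\gamma$ of this image, with $m\ne0$ and $\gamma\equiv[ij]$ modulo $2$. A geometric endomorphism $\alpha$ of $J_t$ commutes with a positive power of this element, and hence with $z\mapsto\langle z,\gamma\rangle\gamma$. Thus there is a scalar $\lambda_\gamma$ with $\alpha\gamma=\lambda_\gamma\gamma$ and $\langle\alpha z,\gamma\rangle=\lambda_\gamma\langle z,\gamma\rangle$ for all $z$. If $\gamma$ and $\gamma'$ come from adjacent edges, then $\langle\gamma',\gamma\rangle$ is odd, so $\lambda_\gamma=\lambda_{\gamma'}$. As the graph is connected, all the $\lambda_\gamma$ agree and the vectors $\gamma$ span the Tate module. Hence $\alpha$ acts as a scalar, and so $\alpha\in\Z$.
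\end{proof}

\section{Bounding the rank by descent}

\subsection{Local conditions}
Let $k$ be a complete discretely valued field with perfect residue field of characteristic different from $2$, and let $\vp\colon B\to B'$ be an isogeny of degree $2$ between semistable abelian varieties over $k$. Write $c(B)$ for the order of the $2$-primary part of the geometric component group of the N\'eron model of $B$, and define $\ve(\vp)$ by $c(B')=2^{\ve(\vp)}c(B)$.

For an isogeny $\vp$ of degree $2$ over any completion $k$ of a number field, let $\LL(\vp)$ be the image of the connecting map $B'(k)\to H^1(k,\ker\vp)=k^\times/k^{\times2}$. By Tate local duality, $\LL(\vp)$ and $\LL(\widehat\vp)$ are orthogonal complements for the Hilbert symbol. We call a class in $k^\times/k^{\times2}$ \emph{unramified} if it has even valuation.

\begin{lem}\label{lem-local}
We have $\ve(\vp)\in\{-1,0,1\}$ and $\ve(\widehat\vp)=-\ve(\vp)$. Moreover, $\ve(\vp)=1$ if and only if $\ker\vp$ lies in the toric part of $B[2]$. If $k$ is a finite extension of $\Q_p$ with $p$ odd, then:
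\begin{enumerate}
\item if $\ve(\vp)\le0$, every class in $\LL(\vp)$ is unramified;
\item if $\ve(\vp)\ge0$, every unramified class lies in $\LL(\vp)$;
\item if $c(B)=2$ and $c(B')=1$, then $\LL(\vp)=1$ and $\LL(\widehat\vp)=k^\times/k^{\times2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $X$ and $Y$ be the character groups of the toric parts of the reductions of $B$ and of its dual. The component group of $B$ is the cokernel of the injection $Y\to\Hom(X,\Z)$ given by the monodromy pairing \cite[\S11]{SGA7}. The isogeny induces injections $\Hom(X,\Z)\to\Hom(X',\Z)$ and $Y\to Y'$, of indices $a$ and $b$, say, so that $2^{\ve(\vp)}=a/b$. These are the indices on two of the three graded pieces of the inclusion $T_2B\subset T_2B'$, so $ab$ divides $2$. Passing to $\widehat\vp$ interchanges $a$ and $b$, and $a=2$ exactly when $\ker\vp$ is toric. This proves the first assertions.

If $\ve(\vp)\le0$, then $a=1$, so $\vp$ is surjective on component groups. It is also \'etale and surjective on the identity components of the N\'eron models. It is therefore surjective on points over the maximal unramified extension of $k$. This proves (1), and (2) follows by duality.

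For (3), the order of $\LL(\vp)$ is twice the Tamagawa number of $B'$ divided by that of $B$ \cite[Lemma 3.8]{Sch}. The odd parts of the two Tamagawa numbers agree. Their $2$-parts are $1$ and $2$, because Galois acts trivially on a group of order $2$. Hence $\LL(\vp)=1$, and duality gives the rest.
\end{proof}

\subsection{Chains of 2-isogenies}
Let $K$ be a number field and let $A/K(t)$ be a principally polarized abelian variety of dimension $g$. Assume that $A$ is semistable everywhere and that its set $\Sigma$ of bad points is contained in $\PP^1(K)$. Let $\tau_s$ denote the toric rank at $s\in\Sigma$. Assume also that there is a Galois-stable flag
\[
0=V_0\subset V_1\subset\dots\subset V_{2g}=A[2],\qquad \dim V_i=i,\qquad V_{2g-i}=V_i^\perp .
\]
Put $A_i=A/V_i$ and $i^*=2g+1-i$. The isogenies $\vp_i\colon A_{i-1}\to A_i$ have degree $2$, their composite is multiplication by $2$ on $A$, and $\vp_{i^*}$ is dual to $\vp_i$.

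Let $c_i(s)$ and $\ve_i(s)$ denote $c(A_i)$ and $\ve(\vp_i)$ over the completion of $K(t)$ at $s$, and let $W_s\subset A[2]$ be the toric part. The toric part of $A_{i-1}[2^\infty]$ is the image of that of $A[2^\infty]$, so Lemma \ref{lem-local} gives
\begin{equation}\label{eq-eps}
\ve_i(s)=1\iff V_i\cap W_s\ne V_{i-1}\cap W_s,\qquad \ve_{i^*}(s)=-\ve_i(s).
\end{equation}
Setting $\Sigma_i=\{s\in\Sigma:\ve_i(s)=1\}$, we obtain
\begin{equation}\label{eq-count}
\sum_{i=1}^{2g}\#\Sigma_i=\sum_{s\in\Sigma}\tau_s .
\end{equation}

We call $A$ \emph{adjustable} if, in addition, there are points $s_1,\dots,s_{2g}\in\Sigma$, not necessarily distinct, and a set $I$ containing exactly one index from each pair $\{i,i^*\}$, such that
\begin{itemize}
\item[(A1)] $c_{i-1}(s_i)=2$ and $c_i(s_i)=1$ for all $i$;
\item[(A2)] $\ve_j(s_i)\le0$ for all $i,j\in I$;
\item[(A3)] $\tau_{s_i}=1$ for all $i\notin I$.
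\end{itemize}

\begin{lem}\label{lem-adjustable}
The Jacobians in Theorem \ref{thm-construction} are adjustable over every number field.
\end{lem}

\begin{proof}
The flag $V_1=\langle[12]\rangle$, $V_2=\langle[12],[34]\rangle$, $V_3=\langle[12],[34],[35]\rangle$ is self-dual and stable under $G$. The group $W_s$ is spanned by the vanishing cycles at $s$. An irreducible fibre with one node of thickness $m$ has component group $\Z/m\Z$, and one with two nodes of thickness $1$ has trivial component group. This determines $c_0$, and \eqref{eq-eps} determines the other $c_i$. In the last row, we use that $[35]+[46]=[12]$.
\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{c|ccccc}
\text{type}&c_0&c_1&c_2&c_3&c_4\\ \hline
{[13]^2}&2&1&1&1&2\\
{[35]^2}&2&2&1&2&2\\
{[34]^1}&1&1&2&1&1\\
{[12]^1}&1&2&2&2&1\\
{[35]^1[46]^1}&1&2&1&2&1
\end{array}
\]
Thus the points of Theorem \ref{thm-construction}(3) satisfy (A1)--(A3) with $I=\{2,4\}$.
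\end{proof}

\subsection{Choosing auxiliary primes}
For the rest of this section, $A$ is adjustable. After a change of coordinate, we may assume that $\infty\notin\Sigma$. Let $S$ be any finite set of places, containing the archimedean places and those above $2$, that is large enough for the following to hold: the ring $\OO_S$ of $S$-integers is a principal ideal domain; $\Sigma\subset\OO_S$, and differences of distinct elements of $\Sigma$ are units; and the $\vp_i$ extend to isogenies of abelian schemes over $\PP^1_{\OO_S}\setminus\Sigma$.

Let $w\notin S$ and $t\in K_w$. If $t$ does not reduce to a point of $\Sigma$, then the $A_{i,t}$ have good reduction. Suppose instead that $w(t-s)=1$ for some $s\in\Sigma$. By Abhyankar's lemma, the Tate modules $T_2A_i$ are tamely ramified along the section $s$. The inertia group of $K_w$ and the inertia group of $K(t)$ at $s$ both surject onto the local tame fundamental group at $(s,w)$, so they act on $T_2A_i$ through the same group. Semistability and the $2$-part of the component group depend only on this action \cite[\S3 and \S11]{SGA7}. Hence $A_{i,t}/K_w$ is semistable, and
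\begin{equation}\label{eq-specialize}
c(A_{i,t})=c_i(s),\qquad \ve(\vp_{i,t})=\ve_i(s).
\end{equation}

A \emph{datum} is a finite set of places $T\supset S$ together with points $t_v\in K_v\setminus\Sigma$ for $v\in T$. To a datum we attach the finite groups
\[
H_i=\big\{a\in K^\times/K^{\times2}:\ a\text{ is unramified outside }T\text{ and }a\in\LL(\vp_{i,t_v})\text{ for all }v\in T\big\}.
\]
To \emph{add a prime $w$ at $s$} means to adjoin a prime $w\notin T$ to $T$, along with a point $t_w$ satisfying $w(t_w-s)=1$.

\begin{lem}\label{lem-one-prime}
Add a prime $w$ at $s_i$, and let $H_j'$ denote the groups attached to the new datum.
\begin{enumerate}
\item If $\ve_j(s_i)\le0$, then $H'_j\subset H_j$. If $\ve_j(s_i)\ge0$, then $H_j'\supset H_j$.
\item The group $H_i'$ consists of the elements of $H_i$ that are squares in $K_w$.
\item If $H_i'\ne H_i$, then $H_{i^*}'=H_{i^*}$. If $H_i'=H_i$, then $H'_{i^*}$ is generated by $H_{i^*}$ and one class that is ramified at $w$.
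\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) follow from \eqref{eq-specialize}, (A1) and Lemma \ref{lem-local}, which also show that $H'_{i^*}$ is subject to no condition at $w$. By Poitou--Tate duality \cite[Theorem 2.3.4]{MR04}, the image of $H_i$ in the group of unramified classes at $w$ and the image of $H'_{i^*}$ under the valuation $w$ modulo $2$ are orthogonal complements. Both ambient groups have order $2$, so exactly one of the two images is nontrivial. This is (3).
\end{proof}

\begin{lem}\label{lem-datum}
Every datum can be extended to one for which $H_i=\langle a_i\rangle$ for $1\le i\le 2g$, where the divisors of $a_1,\dots,a_{2g}$ are linearly independent modulo $2$.
\end{lem}

\begin{proof}
We add primes in three stages, using Lemma \ref{lem-one-prime} throughout. The required primes exist by the Chebotarev density theorem.

First, as long as $H_i\ne1$ for some $i\in I$, add a prime at $s_i$ where some element of $H_i$ is not a square. This shrinks $H_i$, and by (A2) it enlarges no $H_j$ with $j\in I$. We arrive at $H_i=1$ for all $i\in I$.

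Second, for each $i\in I$, add one more prime at $s_i$. This produces a class $a_{i^*}\in H_{i^*}$ that is ramified at the new prime. By (A2), the groups $H_j$ with $j\in I$ remain trivial and the groups $H_{j^*}$ do not shrink.

Third, consider each $i\in I$ in turn. By (A3) and \eqref{eq-eps}, we have $\ve_j(s_{i^*})=0$ for $j\ne i,i^*$, so a prime added at $s_{i^*}$ can affect only $H_i$ and $H_{i^*}$. As long as $H_{i^*}\ne\langle a_{i^*}\rangle$, add a prime at $s_{i^*}$ where $a_{i^*}$ is a square but some other element of $H_{i^*}$ is not. We arrive at $H_{i^*}=\langle a_{i^*}\rangle$, with $H_i$ still trivial. Now add a last prime at $s_{i^*}$ where $a_{i^*}$ is a square. This leaves $H_{i^*}$ unchanged and gives $H_i=\langle a_i\rangle$, with $a_i$ ramified at the new prime.

Each $a_j$ is ramified at a prime where all those constructed before it are unramified, which proves the independence.
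\end{proof}

\subsection{Bounding the Selmer groups}
Fix a datum as in Lemma \ref{lem-datum}. By the independence of the divisors, the $2g$ characters $(z_v)\mapsto\prod_v(a_i,z_v)_v$ of $\prod_{v\in T,\,v\nmid\infty}K_v^\times$ are independent. We may therefore choose $z_v\in K_v^\times$ for $v\in T$, with $z_v=1$ at the archimedean places, such that
\begin{equation}\label{eq-signs}
\prod_{v\in T}\big(a_i,\ z_v(t_v-s_i)\big)_v=-1\qquad\text{for }1\le i\le 2g.
\end{equation}

\begin{thm}\label{thm-selmer}
Let $u,z\in\OO_T$ and put $t=u/z$. Suppose that
\begin{enumerate}
\item $(u,z)$ is sufficiently close to $(z_vt_v,z_v)$ at each finite $v\in T$;
\item $z>0$ and $t$ is sufficiently close to $t_v$ at each real place $v$;
\item the elements $u-sz$, for $s\in\Sigma$, generate distinct nonzero prime ideals $\p_s$ of $\OO_T$.
\end{enumerate}
Then the Selmer group $\Sel(\vp_{i,t})\subset K^\times/K^{\times2}$ has dimension at most $\#\Sigma_i-1$ for every $i$.
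\end{thm}

\begin{proof}
A class in $K_v^\times/K_v^{\times2}$ lies in $\LL(\vp_{i,t})$ exactly when the corresponding torsor under $A_{i-1,t}$ has a $K_v$-point. These torsors form a smooth proper family over $\PP^1\setminus\Sigma$, so $\LL(\vp_{i,t})$ is locally constant in $t$. Thus $\LL(\vp_{i,t})=\LL(\vp_{i,t_v})$ for all $v\in T$.

By (3), the elements $u$ and $z$ are coprime in $\OO_T$, the only bad primes of $A_t$ outside $T$ are the $\p_s$, and $t-s$ has valuation $1$ at $\p_s$. Applying Hilbert reciprocity to the pair $(a_i,u-s_iz)$ and using \eqref{eq-signs}, we find that
\begin{equation}\label{eq-nonresidue}
a_i\text{ is not a square at }\p_{s_i}.
\end{equation}

By \eqref{eq-specialize} and Lemma \ref{lem-local}(1), the classes in $\Sel(\vp_{i,t})$ are unramified outside $T\cup\{\p_s:s\in\Sigma_i\}$. Taking valuations at the primes $\p_s$ gives a map
\[
\nu=(\nu_s)_{s\in\Sigma_i}\colon\Sel(\vp_{i,t})\longrightarrow\F_2^{\Sigma_i}
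\]
whose kernel lies in $H_i=\langle a_i\rangle$. The local condition at $\p_{s_i}$ is trivial by (A1) and Lemma \ref{lem-local}(3), so \eqref{eq-nonresidue} shows that $a_i\notin\Sel(\vp_{i,t})$. Hence $\nu$ is injective.

It remains to show that $\nu$ is not surjective. Let $b\in\Sel(\vp_{i,t})$. Since $a_{i^*}\in H_{i^*}$, local duality gives $(b,a_{i^*})_v=1$ for all $v\in T$. Hilbert reciprocity then yields
\[
\prod_{s\in\Sigma_i}\left(\frac{a_{i^*}}{\p_s}\right)^{\nu_s(b)}=1 .
\]
We have $s_{i^*}\in\Sigma_i$ by (A1) and \eqref{eq-eps}, and the symbol at $s=s_{i^*}$ is $-1$ by \eqref{eq-nonresidue}. So the image of $\nu$ lies in a hyperplane.
\end{proof}

\section{Infinitely many abelian surfaces of each rank}

The pairs $(u,z)$ required in Theorem \ref{thm-selmer} are provided by the following form of Kai's theorem. Over $\Q$, statements of this kind were deduced from the Green--Tao--Ziegler theorem by Harpaz, Skorobogatov and Wittenberg \cite{HSW}.

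\begin{thm}[{Kai \cite[\S13]{Kai}}]\label{thm-kai}
Let $T$ be a finite set of places of $K$ that contains the archimedean places, and let $\Sigma\subset\OO_T$ be finite. For each finite $v\in T$, let $U_v\subset K_v^2$ be a nonempty open set, and for each real place $v$, let $U_v\subset\R$ be a nonempty open interval. Then there exist $u,z\in\OO_T$ such that $(u,z)\in U_v$ at each finite $v\in T$, such that $z>0$ and $u/z\in U_v$ at each real place $v$, and such that the elements $u-sz$, for $s\in\Sigma$, generate distinct nonzero prime ideals of $\OO_T$.
\end{thm}

\begin{thm}\label{thm-general}
Let $A/K(t)$ be adjustable of dimension $g$, and put $R=\sum_{s}\tau_s-4g$. Let $S_0$ be a finite set of finite places. Then every nonempty open subset of $\prod_{v\in S_0}\PP^1(K_v)$ contains a point $t\in\PP^1(K)\setminus\Sigma$ such that
\begin{enumerate}
\item $\rk A_t(K)\le R$, and $\Sh(A_t/K)[2]=0$ if equality holds;
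\item $A_t$ has semistable bad reduction at some prime outside $S_0$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $S\supset S_0$, and start with a datum for which $(t_v)_{v\in S_0}$ lies in the given open set. Extend it by Lemma \ref{lem-datum}. Theorem \ref{thm-kai} gives a point $t=u/z$ of the open set that satisfies the hypotheses of Theorem \ref{thm-selmer}. The primes $\p_s$ give (2).

The ratio of the orders of the cokernel and the kernel on $K$-points is multiplicative under composition of isogenies, and it equals $2^{\rk A_t(K)}$ for multiplication by $2$. Theorem \ref{thm-selmer} and \eqref{eq-count} therefore give
\begin{align*}
\rk A_t(K)&=\sum_{i=1}^{2g}\Big(\dim_{\F_2}\frac{A_{i,t}(K)}{\vp_{i,t}(A_{i-1,t}(K))}-1\Big)\\
&\le\sum_{i=1}^{2g}\big(\dim_{\F_2}\Sel(\vp_{i,t})-1\big)\le\sum_{i=1}^{2g}(\#\Sigma_i-2)=R .
\end{align*}
If equality holds, then each $\vp_{i,t}$ is injective on $\Sh(A_{i-1,t}/K)$. Their composite, which is multiplication by $2$, is then injective on $\Sh(A_t/K)$.
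\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-main} and \ref{thm-pencil}]
Let $f$ be given by Theorem \ref{thm-construction}. By Lemma \ref{lem-adjustable}, Theorem \ref{thm-general} applies to $J$, with $R=\sum_s\tau_s-8=r$. Let $S_0$ be a finite set of finite places and let $U\subset\prod_{v\in S_0}\PP^1(K_v)$ be a nonempty open set.

By \cite[Theorem 3.5.3]{SerTG}, there are a finite set $S_1$ of finite places, disjoint from $S_0$, and a nonempty open set $U_1\subset\prod_{v\in S_1}\PP^1(K_v)$ that does not meet the thin set of Lemma \ref{lem-thin}. Apply Theorem \ref{thm-general} to $U\times U_1$. We obtain a $K$-rational point $t\in U$ with
\[
\rk J_t(K)=r,\qquad\End(J_{t,\overline K})=\Z,\qquad\Sh(J_t/K)[2]=0 .
\]
This proves Theorem \ref{thm-pencil}.

Finally, suppose that finitely many such Jacobians have been found, and let $S_0$ contain all of their bad primes. The new Jacobian $J_t$ has semistable bad reduction at a prime outside $S_0$, so it does not have potentially good reduction there. It is therefore not isogenous over $\overline K$ to any of the earlier ones. Repeating this argument proves Theorem \ref{thm-main}.
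\end{proof}

\end{document}
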